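\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathsf E}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}

\def\QED{\begin{flushright} QED \end{flushright}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{On the regularity of the effective Hamiltonian of random Hamilton-Jacobi-Bellman equations with superlinear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is concerned with the effective Hamiltonian of the possibly degenerate equation
\begin{equation}\label{HJ}
\left\{\begin{array}{ll}
-u_t-\frac12{\rm tr}\left(\sigma\sigma^*(x,t)D^2u\right)+H(x,t,Du)+V(x,t)=0 & {\rm in}\;\R^N\times(0,T)\\
u(x,T)=P\cdot x & {\rm for}\; x\in\R^N
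\end{array}\right.
\end{equation}
in any dimension $N\geq1$. The maps $H$ and $\sigma$ are deterministic and $\Z^{N+1}$-periodic in $(x,t)$, $\sigma$ is Lipschitz, and $H$ is continuous and convex in $p$. For some $q>1$ and $\delta,M>0$ we assume
\begin{equation}\label{Hyp1}
\delta|p|^q-M\leq H(x,t,p)\leq M(1+|p|^q),
\end{equation}
\begin{equation}\label{Hyp2}
\mbox{either $\sigma=0$,\quad or $q>2$ and $p\mapsto H(x,t,p)-\delta\, p\cdot p$ is convex.}
\end{equation}
The potential is a function $V(x,t,\xi)$ of independent standard Gaussian variables $\xi=(\xi_X)_{X\in\Z^{N+1}}$. It is continuous in $(x,t)$ and covariant under integer translations. For some integer $r_0\geq1$ and some $\alpha>N+1$ we assume
\begin{equation}\label{Hyp3}
\begin{array}{c}
\mbox{$V(x,t,\cdot)$ is nonnegative, convex, and depends only}\\
\mbox{on the $\xi_X$ with $X$ within distance $r_0$ of $(t,x)$,}
\end{array}
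\end{equation}
\begin{equation}\label{Hyp4}
\EE\Big(\sup_{[0,1]^{N+1}}V\Big)^\alpha<\infty .
\end{equation}
If $u_T$ denotes the solution of (\ref{HJ}), the effective Hamiltonian is the limit in probability
$$\bar H(P)=-\lim_{T\to\infty}u_T(0,0)/T .$$

The H\"older estimates of Cardaliaguet \cite{Ca} (see also Cannarsa, Cardaliaguet \cite{CC}) were motivated by the homogenization of such equations. Homogenization was then proved by Schwab \cite{Sc} and, for degenerate superquadratic equations, by Jing, Souganidis, Tran \cite{JST}. Much less is known about the limit equation. It is conjectured that, in media with short range dependence, $\bar H$ and its Legendre transform $\bar L$ have no corners (see Bakhtin, Khanin \cite{BK}). This is known when a symmetry gives a formula, as for $H=|p|^2/2$ in \cite{BCK}. Bakhtin and Dow \cite{BD} proved that $\bar L$ is differentiable for first order equations with Poisson potentials. They left open the other half of the conjecture: the strict convexity of $\bar L$, or equivalently the differentiability of $\bar H$. For planar lattice models, both halves were recently obtained for exponential first passage percolation \cite{OA}, and the first one for the corner growth model \cite{JRS}.

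We prove the second half, in every dimension, for potentials with a power tail of any order:
\begin{equation}\label{Hyp5}
\EE\Big(\inf_{O}V\Big)^\beta=\infty\qquad\mbox{for some ball $O\subset\R^{N+1}$ and some $\beta<\infty$.}
\end{equation}

\begin{Theorem}\label{main}
Under (\ref{Hyp1})--(\ref{Hyp5}), $\bar H$ is of class $C^1$ on $\R^N$. Equivalently, $\bar L$ is strictly convex.
\end{Theorem}

A typical potential is $V=\varepsilon\sum_X\omega_X\,\chi(\cdot-X)$, where $\chi\geq0$ is a nonzero continuous bump and the $\omega_X$ are independent Pareto variables of index larger than $N+1$. These are convex functions of Gaussian variables, because the Gaussian tail is log-concave. The constant $\varepsilon>0$ is arbitrary, whereas for $\varepsilon=0$ corners do occur (take $H=|p|+|p|^q$). As in \cite{Ca}, no smoothness of $H$ in $(x,t)$ is needed.

Assumption (\ref{Hyp5}) is used only to produce fluctuations of polynomial size. The core of the paper is the following statement, which also applies to light tails.

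\begin{Theorem}\label{dicho}
Assume (\ref{Hyp1})--(\ref{Hyp4}). If $\bar H$ is not differentiable at $P$, then for every $\kappa>0$
$$\EE\,|u_T(0,0)+T\bar H(P)|=O(T^\kappa)\qquad\mbox{as the integer $T\to\infty$.}$$
\end{Theorem}

For light tails, the differentiability of $\bar H$ is thus reduced to the positivity of the fluctuation exponent, which we do not prove.

Throughout, $u_T$ is understood as a value function. Let $L(x,t,v)=\sup_p(-p\cdot v-H(x,t,p))$, which grows like $|v|^{q'}$ with $q'=q/(q-1)$. The medium being frozen, a {\em process} is a weak solution of $d\gamma=v\,dt+\sigma(\gamma,t)\,dW$ with a progressively measurable control $v$. Its {\em payoff} on $[t,t+s]$ is
\begin{equation}\label{ControlPb}
\E\left[\int_t^{t+s}\big(V(\gamma,r)-L(\gamma,r,v)\big)\,dr-P\cdot\big(\gamma(t+s)-\gamma(t)\big)\right].
\end{equation}
Here $\E$ refers to the process, while $\EE$ and $\PP$ refer to the medium. If $U_P(X,s)$ is the supremum of the payoffs of duration $s$ from $X=(t,x)$, then $u_T(0,0)=-U_P(0,T)$.

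At a corner of $\bar H$, two different velocities are optimal. A controller can use the second one to reach many disjoint tubes parallel to the first, and then pick the best tube. Since this cannot improve on $\bar H(P)$, the tubes must fluctuate very little. This is in the spirit of the rounding of first order phase transitions by disorder \cite{AW}. The difficulty is to compare the cost of reaching the tubes with their fluctuations, up to a constant, without knowing the size of either.

Section 2 shows that controlled diffusions can be replaced by discrete paths, at a logarithmic cost. Section 3 describes the set of displacements which can be achieved at a given cost. The theorems are proved in Section 4. The Appendix contains the proof of a rough rate of convergence.

\section{Estimates on the controlled system}

The main point of this section is Lemma \ref{Chain}, which replaces the Hopf-Cole transform.

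From now on $|\cdot|$ is the supremum norm, $X,X',\dots$ are points of $\Z^{N+1}$ with time coordinate $t(X)$, $e_0=(1,0)$ and $g=2r_0+1$. The constants $c,C$ depend on the data and, locally uniformly, on $P$.

Two points at time distance $s\geq1$ and space distance at most $s$ can be joined with payoff at least $-Cs$. Indeed $V\geq0$, and on intervals $[t,t']$ of length between $1$ and $2$ one can use the feedback $v=(x'-\gamma(r))/(t'-r)$. Its cost is bounded because $\sigma=0$ or $q'<2$.

The {\em steps} of a continuous path $\gamma$ are delimited by the times $s_0<s_1<\dots<s_n$. Here $s_0$ and $s_n$ are the initial and final times, and $s_{k+1}$ is the first time after $s_k$ which is an integer or at which $|\gamma-\gamma(s_k)|=1$.

\begin{Lemma}\label{Rough}
There are $\nu\in(0,1/20]$, a convex function $\bar H:\R^N\to\R$ and events $\G_T(P)$ with $\PP(\G_T(P))\to1$ as $T\to\infty$, such that on $\G_T(P)$, for all $|X|\leq T^{1+\nu}$ and all integers $s\leq T$:
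\begin{itemize}
\item[(i)] $|U_P(X,s)-s\bar H(P)|\leq CT^{1-\nu}$;
\item[(ii)] every process from $X$ of duration $s$ and payoff at least $-T^{1+\nu}$ makes at most $T^2$ steps on average.
\end{itemize}
Moreover $\EE(U_P(0,T)-T\bar H(P))_-\leq CT^{1-\nu}$. All this is locally uniform in $P$.
\end{Lemma}

The proof is given in the Appendix. We call {\em gain} the payoff minus $\bar H(P)$ times the duration. Let $Y(X,X')=Y_P(X,X')$ be the supremum of the gains of the processes going from $X$ to $X'$, and let $D_s=U_P(0,s)-s\bar H(P)$. If $X'-X=(s,z)$, then
\begin{equation}\label{tilt}
Y_{P'}(X,X')=Y_P(X,X')+d_{P'}(s,z),\qquad d_{P'}(s,z)=-(P'-P)\cdot z-s\big(\bar H(P')-\bar H(P)\big).
\end{equation}
For a closed set $\T\subset\R^{N+1}$, we define $Y^\T\leq Y$ in the same way with $V{\bf 1}_\T$ in place of $V$, keeping the same constant $\bar H(P)$.

The map $Y$ is superadditive and stationary. The variable $Y(X,X')$ depends only on the $\xi$'s with time index in $[t(X)-r_0,t(X')+r_0]$, so time intervals separated by $g$ are independent. Finally, $Y$ and $Y^\T$ are suprema of lower semicontinuous convex functions of $\xi$. Such suprema can be restricted to countable families, so nearly optimal processes can be chosen measurably.

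A {\em chain} is a finite sequence $(X_k,w_k)\in\Z^{N+1}\times\R$ with $t(X_k)$ nondecreasing and $|X_{k+1}-X_k|\leq1$. Its {\em arc} from $k$ to $k'\geq k$ has displacement $X_{k'}-X_k$, gain $w_{k'}-w_k$, and {\em outer ends} $X_k-e_0$ and $X_{k'}+2e_0$. The chain has {\em error} at most $\lambda$ if
\begin{equation}\label{arc}
w_{k'}-w_k\leq Y(X_k-e_0,X_{k'}+2e_0)+\lambda\qquad\forall k\leq k'.
\end{equation}

\begin{Lemma}\label{Chain}
Let $\T$ be a closed set. On $\G_T(P)$, if $|X|\leq T^{1+\nu}$, $t(X')-t(X)\leq T$ and $Y(X,X')\geq-T$, there is a chain from $X$ to $X'$ with gain at least $Y(X,X')-1$ and error at most $C\log T$. For the arcs whose $2$-neighbourhood lies in $\T$, (\ref{arc}) holds with $Y^\T$ in place of $Y$.

The same holds for the problem with a free end and duration $s\leq T$, with $U_P(X,s)-s\bar H(P)$ in place of $Y(X,X')$.
\end{Lemma}

{\bf Proof of Lemma \ref{Chain} : } Let $\bar Y$ be the value of the problem, and let $Q$ be the law of a process with gain at least $\bar Y-\varepsilon$. We may assume that the initial $\sigma$-field is trivial. Write $G(s,s')$ for the gain of a sample path on $[s,s']$, before taking the expectation. Set $s_k=s_n$ for $k\geq n$ and
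$$X_k=(\lfloor s_k\rfloor,\lfloor\gamma(s_k)\rfloor),\qquad w_k=-\E\,[G(s_k,s_n)\,|\,{\cal F}_{s_k}].$$
We show that this random chain has the required properties with positive probability.

We first check that conditioning is cheap. Let $k\leq k'$, let $E\in{\cal F}_{s_{k'}}$ have probability $\pi>0$, and set $Z_t=Q(E|{\cal F}_t)$ and $a=d\langle Z,W\rangle/dt$. By Girsanov's theorem, under $Q^1=Q(\cdot|E)$ and $Q^2=Q(\cdot|E^c)$ the path $\gamma$ is an admissible process, with controls
$$v^1=v+\frac{\sigma a}{Z},\qquad v^2=v-\frac{\sigma a}{1-Z}.$$
The energy of a Girsanov drift is at most twice the relative entropy (see \cite{Le}). Hence
$$\E\int\frac{|a|^2}{Z(1-Z)}\,dt\leq-2\pi\log\pi-2(1-\pi)\log(1-\pi)\leq2\pi\log(e/\pi).$$
By (\ref{Hyp2}), either $\sigma=0$ or $L$ is uniformly semiconcave in $v$. Since $Zv^1+(1-Z)v^2=v$, in both cases
$$ZL(v^1)+(1-Z)L(v^2)\leq L(v)+C\frac{|a|^2}{Z(1-Z)}.$$
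So the gains $J^1,J^2$ of the two conditioned processes satisfy $\pi J^1+(1-\pi)J^2\geq\bar Y-\varepsilon-C\pi\log(e/\pi)$. As $J^2\leq\bar Y$, we obtain, with obvious notation,
$$\E^1\left[G^1(s_0,s_{k'})-w_{k'}\right]=J^1\geq\bar Y-\varepsilon/\pi-C\log(e/\pi).$$
The law $(Z_{s_k}/\pi)\,Q$ is also admissible. It agrees with $Q^1$ up to time $s_k$ and uses the control $v$ afterwards. Therefore $\E^1[G^1(s_0,s_k)-w_k]\leq\bar Y$. Subtracting,
\begin{equation}\label{cond}
\E^1\,G^1(s_k,s_{k'})\geq\E^1[w_{k'}-w_k]-\varepsilon/\pi-C\log(e/\pi).
\end{equation}

Now fix $\bar X,\bar X'$, and let $E$ be the event that $X_k=\bar X$, $X_{k'}=\bar X'$ and the inequality in (\ref{arc}) fails for $(k,k')$. Conditionally on ${\cal F}_{s_k}$, the part of $Q^1$ between $s_k$ and $s_{k'}$ can be joined to the outer ends at bounded cost. So the left-hand side of (\ref{cond}) is at most $Y(\bar X-e_0,\bar X'+2e_0)+C$. Hence $\lambda\leq C+\varepsilon/\pi+C\log(e/\pi)$, which gives
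$$\pi\leq\max(\varepsilon,e^{1-\lambda/C}).$$
The same argument applies to $Y^\T$ if we add to $E$ the condition that the $2$-neighbourhood of the arc lies in $\T$.

By Lemma \ref{Rough}(ii), $n\leq2T^2$ with probability at least $1/2$. In that case only $T^C$ choices of $(k,k',\bar X,\bar X')$ matter. We conclude by a union bound, taking $\lambda$ a large multiple of $\log T$ and $\varepsilon$ small.
\QED

The size of the fluctuations is measured by
$$S(t)=1+\max_{s\in\Z,\;1\leq s\leq t}\EE(D_s)_-\ \leq\ Ct^{1-\nu}\qquad(t\geq1).$$
Concatenating nearly optimal processes, with a gap $g$ used to reach a nearby lattice point, gives
\begin{equation}\label{sub}
\EE(D_{s+s'})_-\leq\EE(D_s)_-+S(s')+C,\qquad\mbox{and so}\quad S(mt)\leq CmS(t)\quad(m\geq1).
\end{equation}

\begin{Lemma}\label{Tail}
We have $\EE|D_s|\leq CS(s)$. Moreover, for $\lambda>0$ and $t\geq1$,
$$\PP\big(Y(0,X')>\lambda\mbox{ for some $X'$ with }t(X')\leq t\big)\leq CS(t)/\lambda .$$
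\end{Lemma}

{\bf Proof of Lemma \ref{Tail} : } Fix $K>0$ and concatenate as above $k$ nearly optimal processes of duration $s$. The law of each starting point is independent of the medium seen during the following period. So $D_{k(s+g)}$ is at least a sum of $k$ bounded terms, whose conditional means are at least $\EE\min(D_s,K)-C$. Since $D_T/T\to0$ in probability, the law of large numbers for martingales gives $\EE\min(D_s,K)\leq C$. Hence $\EE D_s\leq C$, which proves the first claim.

For the second claim, choose a point $X'$ with $Y(0,X')>\lambda$ and $t(X')$ minimal. The best gain from $X'+ge_0$ up to time $T=\lfloor t\rfloor+g+1$ is independent of this choice, and is at least $-CS(t)$ with probability at least $1/2$. The probability to be estimated is thus at most $2\PP(D_T>\lambda-CS(t))$, and Markov's inequality applies.
\QED

The last tool converts an event of small probability into a bound on a mean. This use of Ehrhard's inequality for lower deviations follows Paouris, Valettas \cite{PV}.

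\begin{Lemma}\label{Gauss}
Let $Z$ be a lower semicontinuous convex function of $\xi$, let $a,r>0$, and assume that $\PP(Z>-a)\geq\pi$ with $\pi\in(0,1/2]$.
\begin{itemize}
\item[(i)] If $\PP(Z>r)\leq c_0\pi^8$, where $c_0>0$ is universal, then $\EE Z_-\leq2a+r$.
\item[(ii)] For $\varepsilon>0$ there is $n=n(\pi,\varepsilon)$ such that $\PP(Z>r)\leq1/n$ implies $\EE Z_-\leq a+\varepsilon(a+r)$.
\end{itemize}
\end{Lemma}

{\bf Proof of Lemma \ref{Gauss} : } Let $\Phi$ be the Gaussian distribution function. Ehrhard's theorem states that $\Psi(\lambda)=\Phi^{-1}(\PP(Z\leq\lambda))$ is concave (\cite{Eh}; see \cite[Chapter 4]{Bo}). Write $\pi=1-\Phi(u_1)$, and assume that $\PP(Z>r)\leq1-\Phi(u_2)$ with $u_2>u_1$. Then $\Psi(-a)\leq u_1$ and $\Psi(r)\geq u_2$. By concavity, $\Psi(-a-u\frac{a+r}{u_2-u_1})\leq u_1-u$ for $u\geq0$. Integrating in $u$,
$$\EE Z_-\leq a+(a+r)\frac{u_1+1}{u_2-u_1}.$$
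This gives (ii). For (i) take $u_2=2u_1+1$, and note that $1-\Phi(u_2)\geq c_0e^{-4u_1^2}\geq c_0\pi^8$.
\QED

\section{Geometry of the reachable sets}

The goal of this section is Lemma \ref{Windows}: the set of displacements achievable within a given time and at a given cost is comparable to a convex body. The shape of this body is unknown, but the constants do not depend on it.

We fix $P$, an exponent $\kappa\in(0,1/2)$ and a function $\bar S:(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{gauge}
\mbox{$\bar S\geq S$ on $[1,\infty)$,\quad $\bar S(t)/t^\kappa$ is nondecreasing,\quad $\bar S(t)/t$ is nonincreasing.}
\end{equation}
Constants may now depend on $\kappa$, but not on $\bar S$. For $y\in\R^{N+1}$ we set
$$f(y)=\max_{|X-y|\leq1}\EE\,Y(0,X)_-\ ,\qquad\W(t,\ell)=\{y\in\R^{N+1}\;:\;t(y)\leq t,\ f(y)\leq\ell\},$$
where $Y(0,X)=-\infty$ if $t(X)\leq0$. The function $f$ is subadditive, since a lattice point within $1$ of $y+y'$ is a sum of lattice points within $1$ of $y$ and of $y'$. For large $s$,
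\begin{equation}\label{base}
\mbox{$\W(s,s)$ contains a cube of radius $cs$},\qquad\W(20s,20s)\subset\{|y|\leq Cs\}.
\end{equation}
The first fact follows from the joining bound at the start of Section 2. The second one follows from (\ref{tilt}) and Lemma \ref{Rough}(i), with $P'-P$ equal to plus or minus a basis vector.

Define
$$n_0=2N+3,\qquad C_0=50n_0^2,\qquad K_0=2(N+1)C_0,\qquad\mu_0=\frac1{20K_0}.$$
Fix an integer $R_0$ larger than $4/\mu_0$ and than the ratio $C/c$ in (\ref{base}). A {\em window} for $(t,\ell)$ consists of a point $b$ and a symmetric convex body $B$ such that
\begin{equation}\label{window}
b+B\subset\W(t,\ell),\qquad\W(20t,20\ell)\subset R_0B.
\end{equation}
By (\ref{base}), $(t,t)$ has a window for large $t$. We write $\|\cdot\|$ for the norm with unit ball $B$, and we call {\em cell} a translate of $B/8$. Note that $\|b\|\leq R_0$ and that $|t(y)|\leq t/2$ on $B$.

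In the next three lemmas, $(b,B)$ is a window for $(t,\ell)$, where $t\geq1$, $\ell\leq t$ and $\ell/\bar S(t)$ is large enough, depending on $m$ when $m$ appears. Since $\bar S(t)\geq t^\kappa$, the numbers $t$, $\ell$ and $\ell/\log t$ are then large. Since $\W(\ell,\ell)\subset R_0B$, the set $B$ contains the cube $\{|y|\leq100g\}$.

\begin{Lemma}\label{Join}
Let $\Gamma,\Gamma'$ be cells with centers $y_0,y_0'$.
\begin{itemize}
\item[(i)] The probability that $Y(X,X')>3\ell+\lambda$ for some $X\in\Gamma$ and some $X'$ with $t(X')-t(X)\leq t'$ is at most $CS(t+t')/\lambda$.
\item[(ii)] Assume that, with probability at least $\pi$, we have $Y(X,X')>-a$ for some $X\in\Gamma$ and $X'\in\Gamma'$, where $a>0$. Then every $y\in y_0'-y_0+2b+B/2$ satisfies
$$f(y)\leq2a+12\ell+C\pi^{-8}S(t(y)+1).$$
\end{itemize}
\end{Lemma}

{\bf Proof of Lemma \ref{Join} : } Fix $X_0$ within $1$ of $y_0-b$. For $X\in\Gamma$ we have $X-ge_0-X_0\in b+B$, so that $Y(X_0,X-ge_0)\geq-2\ell$ with probability at least $1/2$. Among the points $X$ realizing the event under consideration, choose one with $t(X)$ maximal. This choice is independent of the medium seen before time $t(X)-g$. We may therefore replace $X$ by $X_0$, at the price of $3\ell$ in the gain and a factor $2$ in the probability. Now (i) follows from Lemma \ref{Tail}.

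For (ii), let $X_1$ be within $1$ of $X_0+y$. Then $X_1-X'-ge_0\in b+B$ for all $X'\in\Gamma'$. Repeating the argument at the other end, with $t(X')$ minimal, gives
$$\PP\big(Y(X_0,X_1)>-a-6\ell\big)\geq\pi/4.$$
We conclude by Lemma \ref{Tail} and Lemma \ref{Gauss}(i).
\QED

\begin{Lemma}\label{Range}
For every integer $m\geq1$ there is $\rho=\rho(m)$ such that, with probability at least $0.9$:
\begin{itemize}
\item[(i)] $Y(X,X')\leq4\ell$ whenever $X\in2\rho B$ and $t(X')-t(X)\leq2mt$;
\item[(ii)] every chain which starts in $mB$ and has duration at most $mt$, gain at least $-m\ell$ and error at most $\ell$ stays in $\rho B$.
\end{itemize}
Moreover $\W(mt,m\ell)\subset2\rho(5m)B$.
\end{Lemma}

{\bf Proof of Lemma \ref{Range} : } Let $R_1=3R_0+1$, $k=7m+6$ and $\rho=m+k(R_1+1)$. Cover $2\rho B$ by $n$ cells, where $n$ depends only on $\rho$ and $N$. By Lemma \ref{Join}(i), statement (i) holds with probability at least $0.95$.

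We claim that, with probability at least $0.95$,
\begin{equation}\label{cross}
Y(X,X')\leq-2\ell\quad\mbox{if }X,X'\in2\rho B,\ \ \|X'-X\|\geq R_1-\tfrac14,\ \ t(X')-t(X)\leq t+3 .
\end{equation}
Otherwise some pair of cells contains an exception with probability at least $1/(20n^2)$. Then $y=y_0'-y_0+2b$ satisfies $t(y)\leq4t$ and, by Lemma \ref{Join}(ii), $f(y)\leq17\ell$. But $\|y\|\geq R_1-\frac12-2R_0>R_0$, which contradicts (\ref{window}).

Assume (i) and (\ref{cross}), and suppose that a chain as in (ii) leaves $\rho B$. Cut it each time its displacement since the last cut reaches norm $R_1$. This produces at least $k$ arcs, and the first $k$ of them lie in $\rho B$. At most $m$ of these last longer than $t$, and they gain at most $5\ell$ each. The others gain at most $-\ell$ by (\ref{cross}). The rest of the chain gains at most $5\ell$. So the total gain is at most $-(k-m)\ell+5m\ell+5\ell<-m\ell$, a contradiction.

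Finally let $y\in\W(mt,m\ell)$ and $|X-y|\leq1$. Use Markov's inequality, Lemma \ref{Chain}, and the first part of the lemma with $5m$ in place of $m$. With probability at least $1/2$, (i) holds for $5m$ and
\begin{equation}\label{geo}
\mbox{some chain from $0$ to $X$ has gain $\geq-4f(y)-1$, has error $\leq\ell$, and stays in $\rho(5m)B$.}
\end{equation}
In particular $y\in2\rho(5m)B$.
\QED

We now show that a fraction of a displacement costs a comparable fraction of its price. Extracting good increments from a long optimal path is an idea of Alexander \cite{Al}. Doing so with a bounded number of cuts goes back to Burago \cite{Bu}, and was used in periodic homogenization by Tran, Yu \cite{TY}.

\begin{Lemma}\label{Fraction}
If $y\in\W(mt,m\ell)$ and $\mu\in[0,1]$, then $f(\mu y+2n_0b)\leq C_0(\mu f(y)+\ell)$.
\end{Lemma}

{\bf Proof of Lemma \ref{Fraction} : } We use the theorem of Stromquist and Woodall \cite{SW}: given $n_0$ finite nonatomic measures on an interval, some union of at most $n_0$ subintervals carries the fraction $\mu$ of each measure.

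Take a chain as in (\ref{geo}) and interpolate $k\mapsto(X_k,w_k)$ linearly. Apply the theorem to the variation of the time coordinate, and to the positive and negative variations of the $N+1$ other coordinates. We get $n_0$ intervals, possibly degenerate, with total displacement $\mu X$ and total gain at least $-4\mu f(y)-1$.

Replace each interval $[k,k']$ by the arc from $\lceil k\rceil$ to $\max(\lceil k\rceil,\lfloor k'\rfloor)$. By Lemma \ref{Range}(i), no arc and in particular no single step gains more than $5\ell$. So the replacement loses at most $10\ell$ per interval, and each of the $n_0$ arcs gains at least $-4\mu f(y)-1-15n_0\ell$. The outer ends $X_i,X_i'$ of these arcs therefore satisfy
$$Y(X_i,X_i')>-a:=-4\mu f(y)-17n_0\ell,\qquad\Big|\sum_i(X_i'-X_i)-\mu y\Big|\leq6n_0 .$$

The number of cells needed to cover $2\rho(5m)B$ is bounded in terms of $m$. Hence there are fixed cells, with centers $y_i,y_i'$, which contain such points with probability at least $\pi(m)>0$. The vector $w=\frac1{n_0}(\mu y-\sum_i(y_i'-y_i))$ belongs to $B/2$. Lemma \ref{Join}(ii) gives $f(y_i'-y_i+2b+w)\leq2a+13\ell$ for each $i$, and we add these inequalities.
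\QED

\begin{Lemma}\label{Windows}
There is a constant $A$ with the following property. Call $(t,\ell)$ {\em admissible} if $t\geq1$ and $A\bar S(t)\leq\ell\leq t$. Every admissible pair has a window $(b(t,\ell),B(t,\ell))$, to which Lemma \ref{Join} and Lemma \ref{Range} with $m=R_0$ apply. Moreover, for admissible pairs and $\lambda\geq2$,
\begin{equation}\label{compare}
\begin{array}{ll}
B(t',\ell')\subset R_0\,B(t,\ell)&\mbox{if }t'\leq t,\ \ell'\leq\ell,\\[1mm]
B(t',\ell')\subset\lambda^C\,B(t,\ell)&\mbox{if }t'\leq\lambda t,\ \ell'\leq\lambda\ell.
\end{array}
\end{equation}
\end{Lemma}

{\bf Proof of Lemma \ref{Windows} : } Let $K=K_0^{1/\kappa}$. Choose $A$ so large that the three previous lemmas apply, for all $m\leq20K+R_0$, as soon as $\ell\geq(A/K_0)\bar S(t)$.

Let $(t',\ell')$ be admissible, and set $\ell=\ell'/K_0$ and $t=\max(t'/K,\ell)$. Then $t\leq t'/K_0$ and $\ell\geq(A/K_0)\bar S(t)$. Either $t=\ell$, or $(t,\ell)$ is admissible by (\ref{gauge}). By induction we may therefore assume that $(t,\ell)$ has a window $(b,B)$.

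The set $\W'=\W(20t',20\ell')\subset\W(20Kt,20K\ell)$ is bounded by Lemma \ref{Range}, and it has interior points. Choose $y_0,\dots,y_N\in\W'$ whose determinant is at least half of the supremum, in absolute value. By Cramer's rule,
$$\W'\subset\Big\{\sum_j\lambda_jy_j\;:\;|\lambda_j|\leq2\Big\}.$$
For $\lambda_j\in[0,\mu_0]$, Lemma \ref{Fraction} shows that $y=\sum_j(\lambda_jy_j+2n_0b)$ satisfies
$$f(y)\leq(N+1)C_0(20\mu_0\ell'+\ell)=\ell',\qquad t(y)\leq(N+1)(20\mu_0t'+2n_0t)\leq t'.$$
These points form a parallelepiped $b'+B'$ with $\W'\subset(4/\mu_0)B'$. So $(b',B')$ is a window for $(t',\ell')$, with the same constant $R_0$.

The first line of (\ref{compare}) follows from (\ref{window}) and symmetry. If $(t,\ell)$ is admissible, so is $(2t,2\ell)$, and $B(2t,2\ell)\subset CB(t,\ell)$ by the last assertion of Lemma \ref{Range}. Iterating gives the second line.
\QED

\section{Regularity of the effective Hamiltonian}

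We prove Theorem \ref{dicho} by contradiction, and then deduce Theorem \ref{main}. Assume that $F=-\partial\bar H(P)$ is not a single point, and that the conclusion of Theorem \ref{dicho} fails. Set $\phi(t)=1+\EE(D_t)_-$. By Lemma \ref{Tail}, $\phi(t)/t^\kappa$ is unbounded for some $\kappa\in(0,\nu/2)$.\\

{\bf Choice of the scale : } We use the classical device of P\'olya peaks. Take a large integer at which $\phi(t)/t^\kappa$ exceeds all its earlier values, and let $t_*$ maximize $\phi(t)/t^{1-\kappa}$ from that integer on. This is possible because $\phi(t)\leq Ct^{1-\nu}$. Set
$$S_*=\phi(t_*),\qquad\bar S(t)=S_*\max\left\{(t/t_*)^\kappa,\ (t/t_*)^{1-\kappa}\right\}.$$
Then $\bar S$ satisfies (\ref{gauge}), $t_*$ can be taken arbitrarily large, and
\begin{equation}\label{size}
S_*\geq t_*^\kappa,\qquad\bar S(t)\leq Ct^{1-\kappa}\quad\mbox{for }t\geq t_* .
\end{equation}
We are going to show that $S_*\leq S_*/2+C$, which is absurd for large $t_*$.\\

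{\bf Chains with an extreme velocity are straight : } Let $v_1,v_2$ be the ends of a Euclidean diameter of $F$, and set
$$\Delta(s,z)=(v_1-v_2)\cdot(sv_1-z).$$
Every $v\in F$ is at least as close to $v_2$ as $v_1$ is, which gives
\begin{equation}\label{exposed}
|v-v_1|^2\leq2\Delta(1,v)\qquad\forall v\in F.
\end{equation}
The {\em deficit} of an arc is the value of $\Delta$ at its displacement. Fix $\omega\in(0,1)$ and let $\eta=\omega^2/16$.

\begin{Lemma}\label{Straight}
With probability tending to $1$ as $T\to\infty$, the following holds for every chain which starts within $\frac12T^{1+\nu}$ of the origin and has duration at most $T$, gain at least $-T^{1-\kappa/2}$ and error at most $T^{1-\kappa/2}$. Its deficit is at least $-\eta T/2$. If its deficit is at most $4\eta T$, then the displacement $(s,z)$ of each of its initial arcs satisfies $|z-sv_1|\leq\omega T$.
\end{Lemma}

{\bf Proof of Lemma \ref{Straight} : } For $s\geq0$, we have $d_{P'}(s,z)\leq0$ for all $P'$ if and only if $z\in sF$. Fix $\varepsilon>0$. By compactness there are a finite set ${\cal P}\ni P$ and $\varepsilon'>0$ such that
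$$0\leq s\leq1\ \mbox{ and }\ \max_{P'\in\cal P}d_{P'}(s,z)\leq\varepsilon'\quad\Longrightarrow\quad{\rm dist}(z,sF)\leq\varepsilon .$$
We work on the intersection of the events $\G_{T+3}(P')$, $P'\in\cal P$.

Cut the chain at a point $X_k$ with $|X_k|\leq T^{1+\nu}$. Each of the two parts gains at most $o(T)$, and hence also at least $-o(T)$. By (\ref{tilt}) and Lemma \ref{Rough}(i), the displacement $(s,z)$ of each part then satisfies $d_{P'}(s,z)\leq o(T)$ for $P'\in\cal P$. So ${\rm dist}(z,sF)\leq\varepsilon T$. In particular $X_k$ is within $CT$ of the starting point, and by induction the argument applies to every $k$.

By (\ref{exposed}), each part has deficit at least $-C\varepsilon T$, which gives the first claim. If the total deficit is at most $4\eta T$, that of the initial part is at most $(4\eta+C\varepsilon)T$. Then (\ref{exposed}) gives $|z-sv_1|\leq(\sqrt{8\eta+C\varepsilon}+\varepsilon)T$, which is at most $\omega T$ for small $\varepsilon$.
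\QED

{\bf Straight chains are cheap : } The point of the next lemma is that the cost does not depend on the width $\omega$.

\begin{Lemma}\label{Thin}
There is a constant $C_1$, independent of $\omega$ and $t_*$, such that the following holds if $t_*$ is large enough, depending on $\omega$. For every integer $\tau\geq t_*$, with probability at least $1/3$, there is a chain from time $0$ to time $\tau$ which has gain at least $-C_1\bar S(\tau)$ and is contained in
$$C_1B(\tau,A\bar S(\tau))\cap\{(t,x)\;:\;|x-tv_1|\leq2\omega\tau\}.$$
It satisfies (\ref{arc}) with $\lambda=C\log\tau$ and with $Y^\T$ in place of $Y$, where $\T=\{|x-tv_1|\leq3\omega\tau\}$. The same is true with $v_2$ in place of $v_1$.
\end{Lemma}

{\bf Proof of Lemma \ref{Thin} : } We descend to the scale $\tau$ from very large scales. Let $k_0=\lceil3/\kappa\rceil$. We will choose a large $k_1$, and then a large integer $j_0$, both independently of $\omega$. Set
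$$\varepsilon_j=(j+j_0)^{-2},\qquad n_j=(j+j_0)^{k_0},\qquad\tau_0=\tau,\qquad\tau_{j+1}=n_j(\tau_j-3),$$
$$\ell_j=An_j^{k_1}\bar S(\tau_j),\qquad a_j=100\,\ell_j/\varepsilon_j,\qquad\theta_j=2\eta\prod_{i\geq j}(1+2\varepsilon_i).$$
Since $\bar S(\tau_{j+1})\leq n_j^{1-\kappa}\bar S(\tau_j)$, for large $j_0$ we have $a_{j+1}\leq n_j\ell_j$ and $\theta_j\leq4\eta$. Since $\tau_j\geq2^jt_*$, any fixed power of $n_j$ is negligible compared with any fixed positive power of $\tau_j$, uniformly in $j$, when $t_*$ is large. By (\ref{size}), the pairs $(\tau_j,\ell_j)$ and $(\tau_j,a_j)$ are then admissible. Let
$$B_j=B(\tau_j,\ell_j),\qquad\Omega_j=\{x\in\R^N\;:\;(0,x)\in B_j/8,\ |x|\leq\omega\tau_j\},$$
$$Z_j=\sup\left\{Y\big((0,x),(\tau_j,x')\big)\;:\;x,x'\in\Z^N,\ x\in\Omega_j,\ \Delta(\tau_j,x'-x)\leq(\theta_j-\eta)\tau_j\right\}.$$
Each $Z_j$ is convex in $\xi$. We claim that
\begin{equation}\label{claim}
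\PP(Z_j>-a_j)\geq1/2\qquad\forall j\geq0 .
\end{equation}

{\it Proof of (\ref{claim}) for large $j$ : } Let $T=\tau_j$ and $P'=P-T^{-\nu/2}(v_1-v_2)$. Apply Lemma \ref{Rough} and Lemma \ref{Chain} to the problem with slope $P'$ and a free end, started from $e_0$. With probability tending to $1$, we find $X'=(T,z)$ with $Y_{P'}(0,X')\geq-CT^{1-\nu}$. As in (\ref{base}), we may assume that $|z|\leq CT$, and also that $Y(0,X')\leq CT^{1-\nu}$. Since $-v_1\in\partial\bar H(P)$, (\ref{tilt}) gives
$$Y_{P'}(0,X')\leq Y(0,X')-T^{-\nu/2}\Delta(T,z).$$
Therefore $\Delta(T,z)\leq CT^{1-\nu/2}$ and $Y(0,X')\geq-CT^{1-\nu/2}$. As $\kappa<\nu/2$, this proves (\ref{claim}) for all large $j$.

{\it From $j+1$ to $j$ : } In this step the exponents $C$ do not depend on $k_1$, $j_0$ or $\omega$. Assume that $Z_{j+1}>-a_{j+1}$. Outside events of total probability at most $0.15$, the following facts hold.

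\begin{itemize}
\item By Lemma \ref{Chain}, some pair of points allowed in $Z_{j+1}$ is joined by a chain with gain at least $-a_{j+1}-1$ and error at most $C\log\tau_{j+1}\leq\ell_j$.
\item By Lemma \ref{Range} for the pair $(\tau_{j+1},a_{j+1})$ and by (\ref{compare}), this chain lies in $n_j^CB_j$. By Lemma \ref{Straight}, it lies in $\{|x-tv_1|\leq2\omega\tau_{j+1}\}$.
\item Cut the chain into $n_j$ consecutive arcs of duration $\tau'=\tau_j-3$. Each of them gains at most $5\ell_j$. Indeed, by Lemma \ref{Join}(i) and a union bound over $n_j^C$ cells, this fails with probability at most $n_j^{C-k_1}$.
\item Consequently the negative parts of the gains of these arcs add up to at most $7n_j\ell_j\leq\tau_j^{1-\kappa/2}$. By Lemma \ref{Straight} with $T=\tau_j$, their deficits $\Delta_i$ are at least $-\eta\tau'$.
\end{itemize}

The numbers $\Delta_i+\eta\tau'$ are nonnegative, and their mean is at most $\theta_{j+1}\tau'$. So a proportion at least $\varepsilon_j/2$ of them are at most $(1+\varepsilon_j)\theta_{j+1}\tau'$. One of the corresponding arcs gains at least $-14\ell_j/\varepsilon_j$. Its outer ends $X,X'$ satisfy
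$$t(X')-t(X)=\tau_j,\qquad\Delta(X'-X)\leq(\theta_j-\eta)\tau_j,\qquad Y(X,X')>-15\,\ell_j/\varepsilon_j .$$

There are $n_j$ possible values of $t(X)$. For each of them, two possible positions of $X$ differ by an element of $n_j^C\Omega_j$, by the second fact above. The set $\Omega_j$ is convex and symmetric, and contains the cube of radius $2$. Hence these positions are covered by $n_j^C$ integer translates of $\Omega_j$. By stationarity,
$$\PP(Z_j>-15\,\ell_j/\varepsilon_j)\geq n_j^{-C}.$$
On the other hand, $\PP(Z_j>4\ell_j)\leq Cn_j^{-k_1}$ by Lemma \ref{Join}(i). For large $k_1$, Lemma \ref{Gauss}(i) gives $\EE(Z_j)_-\leq34\,\ell_j/\varepsilon_j\leq a_j/2$. This proves (\ref{claim}).

The lemma follows from (\ref{claim}) for $j=0$, by Lemmas \ref{Chain}, \ref{Range} and \ref{Straight} and by (\ref{compare}), as in the first two facts above. The roles of $v_1$ and $v_2$ are symmetric.
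\QED

{\bf A tube is sometimes almost free : } Fix $\theta\in(0,1/8]$ and an integer $m\geq2$ such that
$$(A+3)\theta^\kappa\leq1/4,\qquad C_1m^{-\kappa}\leq1/8 .$$
Let $t_0=\lfloor(1-2\theta)t_*\rfloor$ and $\tau=mt_0\geq t_*$. Let $(b_\theta,B_\theta)$ be the window of the admissible pair $(\theta t_*,A\theta^\kappa S_*)$. Set
$$\Omega=\{x\;:\;(0,x)\in B_\theta/8,\ |x|\leq\omega\tau\},\qquad\T'=\{(t,x)\;:\;|x-tv_1|\leq7\omega\tau\},$$
$$Z=\sup\left\{Y^{\T'}\big((0,x),(t_0+3,x')\big)\;:\;x,x'\in\Z^N,\ x\in\Omega\right\}.$$
The variable $Z$ is convex in $\xi$, and depends only on the $\xi_X$ with $X$ within $r_0$ of $\T'$.

Cut the chain of Lemma \ref{Thin} into $m$ arcs of duration $t_0$. The best one gains at least $-C_1\bar S(mt_*)/m\geq-S_*/8$. By (\ref{size}), its outer ends satisfy $Y^\T(X,X')>-S_*/6$. By (\ref{compare}), the possible points $X$ are covered by a number of integer translates of $\{0\}\times\Omega$ which is bounded in terms of $\theta$ and $m$. The corresponding translates of $\T'$ contain $\T$. Therefore
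\begin{equation}\label{low}
\PP(Z>-S_*/6)\geq\pi,
\end{equation}
where $\pi\in(0,1/2]$ does not depend on $\omega$ or $t_*$.\\

{\bf A tube almost never gains much : } Here we use the second velocity. Let $B_*=B(t_*,AS_*)$. Lemma \ref{Thin}, applied to $v_2$ with duration $t_*$, provides a deterministic vector
$$y=(t_*,z)\in2C_1B_*\qquad\mbox{with}\qquad|z-t_*v_2|\leq4\omega t_* .$$
Given $n$, let $X_k$ be a lattice point nearest to $ky/n$, for $1\leq k\leq n$. Let $Z^{(k)}$ be the variable $Z$ translated by $X_k$.

Since $B_\theta\subset R_0B_*$, all the starting points involved in the $Z^{(k)}$ lie in $(2C_1+R_0+1)B_*$. By Lemma \ref{Join}(i), there is a constant $C_2$, independent of $n$, $\omega$ and $t_*$, such that
$$\PP\big(\max_kZ^{(k)}>C_2S_*\big)\leq1/2 .$$
The values of $x-tv_1$ at two distinct points $X_k$ differ by at least $t_*(|v_2-v_1|-4\omega)/n-C$. If $\omega$ is small enough, depending on $n$ and $m$, and $t_*$ is large, the $r_0$-neighbourhoods of the tubes $X_k+\T'$ are therefore disjoint. The $Z^{(k)}$ are then independent copies of $Z$, whence
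\begin{equation}\label{up}
\PP(Z>C_2S_*)\leq1/n .
\end{equation}

{\bf End of the proof of Theorem \ref{dicho} : } The constants $\pi$ and $C_2$ being fixed, we choose $n$ large, then $\omega$ small, then $t_*$ large. By (\ref{low}), (\ref{up}) and Lemma \ref{Gauss}(ii),
$$\EE Z_-\leq S_*/4 .$$
Fix $X_0$ within $1$ of $-b_\theta$, and choose $x,x'$ achieving $Z$ up to $1$. We have $(-g,x)-X_0\in b_\theta+B_\theta$, and the medium seen before time $-g$ is independent of $x$. So $\EE\,Y(X_0,(-g,x))_-\leq A\theta^\kappa S_*$. Concatenating and using stationarity, we get, with $s=t_0+3-t(X_0)$,
$$\EE(D_s)_-\leq A\theta^\kappa S_*+S_*/4+C .$$
Since $1\leq t_*-s\leq3\theta t_*$, inequality (\ref{sub}) yields
$$S_*=1+\EE(D_{t_*})_-\leq A\theta^\kappa S_*+S_*/4+\bar S(3\theta t_*)+C\leq S_*/2+C .$$
This contradicts (\ref{size}) for large $t_*$.
\QED

{\bf Proof of Theorem \ref{main} : } A differentiable convex function is $C^1$. By Theorem \ref{dicho}, it is therefore enough to show that, for every $P$, the bound $S(T)=O(T^\kappa)$ fails for some $\kappa>0$.

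After shrinking $O$ and translating it by an integer vector, we may steer a process from $0$ to $5e_0$ through the center of $O$ at bounded cost. This gives $Y(0,5e_0)\geq c\inf_OV-C$. By (\ref{Hyp5}), the probability $\pi=\PP(Y(0,5e_0)>\lambda)$, which tends to $0$ as $\lambda\to\infty$, is at least $\lambda^{-\beta-1}$ for arbitrarily large $\lambda$. For such $\lambda$ set
$$n=\lfloor1/(2\pi)\rfloor,\qquad t_k=k(g+5),\qquad T=t_{n+1}\leq C\lambda^{\beta+1}.$$

For $1\leq k\leq n$, let $E_k$ be the event that $Y(0,X_k)\geq-4S(T)-C\log T$ for some $X_k$ with $t(X_k)=t_k$. By Markov's inequality and Lemma \ref{Chain} with a free end, $\PP(E_k)\geq1/2$. Choose such a point $X_k$ on $E_k$, and take $X_k=t_ke_0$ otherwise. The event
$$E_k'=\left\{Y\big(X_k+ge_0,X_k+(g+5)e_0\big)>\lambda\right\}$$
has probability $\pi$, and it is independent of $E_k$ and of $E_1',\dots,E_{k-1}'$. Hence
$$\PP\Big(\bigcup_k(E_k\cap E_k')\Big)\geq\frac{n\pi}2-\frac{(n\pi)^2}2\geq\frac1{16}.$$
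On this union, $Y(0,X')>\lambda-4S(T)-C\log T$ for some $X'$ with $t(X')\leq T$. Lemma \ref{Tail} then gives
$$S(T)+\log T\geq c\lambda\geq cT^{1/(\beta+1)}$$
for arbitrarily large $T$.
\QED

\section{Appendix : proof of Lemma \ref{Rough}}

Let $a=\min(1,\frac\alpha{N+1}-1)$, $\nu=a/20$ and $r=\min(q',2)$. Here ``with high probability" means with probability tending to $1$ as $T\to\infty$. All the estimates below are locally uniform in $P$.\\

{\bf Removing the large values of $V$ : } We use Martin's bound for greedy lattice animals \cite{Ma}. For i.i.d. nonnegative weights $\zeta_X$ on $\Z^{N+1}$, the expected maximal weight of a connected set of $n$ sites containing the origin is at most
$$Cn\int_0^\infty\PP(\zeta_0>\lambda)^{1/(N+1)}\,d\lambda .$$
The bound extends to stationary weights with a finite range of dependence, by splitting the lattice into finitely many sublattices.

For $h\geq0$, let $\Gamma_h(n)$ be the supremum of $\int(V-h)_+$ along the paths which start within $n$ of the origin and make at most $n$ steps. Such a path meets at most $Cn$ unit cubes, and spends at most one unit of time in each. So (\ref{Hyp4}) gives $\EE\,\Gamma_h(n)\leq Cn(1+h)^{-a}$. Hence
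$$\Gamma_h^*=\sum_{j\geq0}2^{-jr}\,\Gamma_h(2^jT^{1+\nu})\qquad\mbox{satisfies}\qquad\EE\,\Gamma_h^*\leq CT^{1+\nu}(1+h)^{-a}.$$

Consider a process which starts within $T^{1+\nu}$ of the origin and has duration at most $T$. Let $n$ be its number of steps and $K=T^{-1}\E\int|v|^{q'}$. Along each sample path,
$$\int(V-h)_+\leq\Gamma_h^*\left(1+(2n/T^{1+\nu})^r\right).$$
During a step which does not end at an integer time, either the drift part or the martingale part of $\gamma$ moves by at least $1/2$. By Burkholder's inequality, the number of steps of the latter kind has second moment at most $CT^2$. Therefore $\E\,n^r\leq CT^r(1+K)$, and
\begin{equation}\label{excess}
\E\int(V-h)_+\leq C\,\Gamma_h^*\,(1+T^{-\nu r}K).
\end{equation}

From now on $h=T^{1/4}$. With high probability, $\Gamma_0^*\leq T^{1+\nu(1+r)/2}$ and $\Gamma_h^*\leq T^{1-3\nu}$. By (\ref{excess}) at level $0$ and the growth of $L$, the payoff is then at most $CT^{1+2\nu}-cKT$. So a payoff at least $-T^{1+\nu}$ forces $K\leq CT^{2\nu}$, which proves (ii). This applies to nearly optimal processes. If $U^h$ denotes the value for the potential $\min(V,h)$, then (\ref{excess}) gives
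\begin{equation}\label{trunc}
U^h(X,s)\leq U_P(X,s)\leq U^h(X,s)+CT^{1-\nu}\qquad\mbox{for }|X|\leq T^{1+\nu},\ s\leq T.
\end{equation}

{\bf Concentration and almost additivity : } Let $m(s)=\EE\,U^h(0,s)$. Adding or removing one unit of time shows that $|m(s+1)-m(s)|\leq Ch$. Changing all the $\xi_X$ with a given time index changes $U^h$ by at most $Ch$. So Azuma's inequality gives
$$\PP\big(|U^h(X,s)-m(s)|>\lambda\big)\leq2\exp(-c\lambda^2/T^{3/2})\qquad\mbox{for }s\leq T+1 .$$
Thus, with high probability,
\begin{equation}\label{conc}
|U^h(X,s)-m(s)|\leq T^{7/8}(1+|X|/T^2)\qquad\forall X\in\Z^{N+1},\ \forall s\leq T+1 .
\end{equation}
Nearly optimal processes for $U^h(0,\cdot)$ satisfy $\E|\gamma(s)|\leq T^2$. Cut or concatenate such processes at time $s$, using one unit of time to connect $\gamma(s)$ with a nearby lattice point. By (\ref{conc}), which has positive probability, we obtain
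$$|m(s+s')-m(s)-m(s')|\leq CT^{7/8}\qquad\mbox{for }s+s'\leq T.$$

Let $\mu(s)$ be a median of $U_P(0,s)$. By (\ref{trunc}) and (\ref{conc}), $|\mu(s)-m(s)|\leq CT^{1-\nu}$ for $s\leq T$ and $T$ large. Since $\mu$ does not depend on $T$, it follows that
$$|\mu(s+s')-\mu(s)-\mu(s')|\leq C(s+s')^{1-\nu}\qquad\forall s,s'\geq1 .$$
Hence $\mu(s)/s$ has a finite limit $\bar H(P)$, and summing over dyadic scales gives $|\mu(s)-s\bar H(P)|\leq Cs^{1-\nu}$. Together with (\ref{trunc}) and (\ref{conc}), this proves (i). The function $\bar H$ is convex, as a limit in probability of convex functions. The bound on $\EE(U_P(0,T)-T\bar H(P))_-$ follows from $U_P\geq U^h$ and Azuma's inequality.
\QED

\end{document}
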